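\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{{\bf \Sigma}}
\newcommand{\bSc}{\check{\bf \Sigma}}
\newcommand{\bP}{{\bf \Pi}}
\newcommand{\bH}{{\bf H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ms}{\mathrm{SS}}
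\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\iEnd}{\underline{\mathrm{End}}}

\title{Homological mirror symmetry for stacky Clarke mirror pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry, in its microlocal form, for every Clarke mirror pair of stacky Landau--Ginzburg models. The A-model is a category of sheaves, cut out by a microsupport condition which presents a toric orbifold as a Hamiltonian reduction. For every rational K\"ahler class and all bulk parameters, we identify it with the category of matrix factorizations of the dual potential on a formal model of the dual toric stack. Under a properness condition on the singular locus we obtain the usual algebraic category. Special cases include the mirrors of Batyrev--Borisov, of toric complete intersections with nef anticanonical divisor, and of Berglund--H\"ubsch--Krawitz. Along the way, we show that the sheaf quantization of the harmonic oscillator is a category of modules over a Clifford algebra. This is the source of the mirror potential.
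\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $N$ and $M$ be dual lattices of rank $d$. Two stacky fans $\bS\subset N$ and $\bSc\subset M$ whose supports pair nonnegatively determine two Landau--Ginzburg models
\[
(T(\bS),w(\bSc)),\qquad (T(\bSc),w(\bS)).
\]
The ray generators of each fan are the exponents of the potential on the other toric stack. This construction of Clarke \cite{Cl} contains those of Batyrev--Borisov, Givental--Hori--Vafa and Berglund--H\"ubsch--Krawitz. Harder and Lee \cite{HL} call the pair \emph{Clarke dual} if both fans are also simplicial, quasiprojective and convex. They prove the duality of orbifold irregular Hodge numbers
\[
f^{\lambda,\mu}_{\rm orb}(T(\bS),w(\bSc))=f^{d-\lambda,\mu}_{\rm orb}(T(\bSc),w(\bS)).
\]
Wang \cite{Wa} has since studied non-simplicial data. Harder and Lee present their identity as evidence for mirror symmetry. They regard the homological statement for general pairs as out of reach, in part because no Fukaya--Seidel category is available for stacky models.

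Much is known when one of the fans is trivial. If $\bS=0$, the A-model lives on a torus and the B-model has no potential. Mirror symmetry is then the coherent--constructible correspondence \cite{FLTZ,Ku}, which is a statement about wrapped Fukaya categories by \cite{GPS}. If $\bSc=0$, the mirror potential is obtained by counting discs bounded by toric fibres \cite{FOOO,Wo}.

With potentials on both sides, the closest results are those of Nadler \cite{Na1} on $(\C^n,z_1\cdots z_n)$ and of Abouzaid and Auroux \cite{AA} on mirrors of hypersurfaces in tori. See also \cite{HS,Ga} for invertible polynomials, and \cite{She,GHHPS} for Fukaya categories of compact Calabi--Yau hypersurfaces.

The goal of this article is to treat all Clarke dual pairs at once. We define an A-model for $(T(\bS),w(\bSc))$ by microlocal sheaf theory, with no exactness or smoothness assumption on the orbifold, and we compute it.

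\subsection{The microlocal category of a toric Landau--Ginzburg model}
Let $n_1,\dots,n_r\in N$ be the ray generators of $\bS$. We allow the vector $0$ to be added to this list, which will give the mirror potential a constant term. A K\"ahler class on $T(\bS)$ is given by a moment polyhedron
\[
\Delta=\{m\in M_\R\mid \langle m,n_i\rangle+a_i\ge 0\text{ for all }i\}.
\]
If the class is rational, then after translating $\Delta$ and rescaling we may assume that the $a_i$ are integers with $a_i\ge3$. The symplectic orbifold $T(\bS)$ is the reduction of the coisotropic set
\begin{equation}\label{e:delzant}
\{\pi(x_i^2+\xi_i^2)=\langle m,n_i\rangle+a_i\text{ for all }i\}\subset T^*(N_\R/N)\times T^*\R^r,
\end{equation}
whose characteristic leaves are the orbits of an $r$-torus \cite{LT}. The potential $w(\bSc)$ is recorded by the Lagrangian skeleton $\bigcup_{\sigma\in\bSc}\sigma^\perp\times\sigma$ of \cite{FLTZ}, whose ends model a fibre of the potential \cite{GaSh,Zh}. Clarke's inequality $\langle m,n\rangle\ge0$ says exactly that this skeleton lies over the interior of $\Delta$.

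Following Tamarkin \cite{Ta1}, we add an action variable $t\in\R/\Z$. We consider sheaves on $N_\R/N\times\R/\Z\times\R^r$ whose microsupport lies in \eqref{e:delzant} and reduces into the skeleton. Translation in $t$ provides a Novikov parameter $q$. Monodromy around the $i$th characteristic circle provides an operator $u_i$ of degree $2$. We prescribe these monodromies by setting $u_i=b_iu$, where the \emph{bulk parameters} $b_i$ are units of $\C[[q]]$. The objects which are compact modulo $q$ form a $2$-periodic category
\[
\cW(T(\bS),w(\bSc)).
\]
Details are in Section \ref{s:amodel}. No potential on the mirror appears in this definition.

\subsection{Homological mirror symmetry for Clarke mirror pairs}
Our main result is the following.

\begin{theorem}[Theorem \ref{t:main}]\label{t:intro}
Let $(\bS,\bSc)$ be a Clarke dual pair. For all integers $a_i\ge3$ and all $b_i\in\C[[q]]^\times$ there is an equivalence of $2$-periodic $\C[[q]]$-linear categories
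\[
\cW(T(\bS),w(\bSc))\simeq\MF\big(T(\bSc)\times\mathrm{Spf}\,\C[[q]],\,W\big),\qquad W=\sum_{i}b_iq^{a_i}z^{n_i}.
\]
\end{theorem}

The function $W$ is $w(\bS)$, with coefficients given by the K\"ahler and bulk parameters. These need not be generic. Since Clarke duality is symmetric, the theorem gives both directions of mirror symmetry.

Put $K=\C((q))$. Let $\cW_K$ be obtained from $\cW$ by inverting $q$ and adding direct summands.

\begin{theorem}[Theorem \ref{t:alg}]\label{t:intro2}
If the closure in $T(\bSc)_{\C[[q]]}$ of the singular locus $\{W=dW=0\}\subset T(\bSc)_K$ is proper over $\C[[q]]$, then
\[
\cW_K(T(\bS),w(\bSc))\simeq\MF(T(\bSc)_K,W).
\]
\end{theorem}

The hypothesis holds when the B-model represents a smooth complete intersection in a proper toric stack, and when it is an isolated Berglund--H\"ubsch singularity with any diagonal symmetry group (Section \ref{s:app}).

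We prove both theorems for more general skeleta, which spread over large polyhedral regions in $\Delta$ and are mirror to other toric models of $T(\bSc)$ over $\C[[q]]$. We also prove a generation result. Every object over such a region with the prescribed behaviour at infinity is isomorphic, after inverting $q$, to an object on the skeleton (Proposition \ref{p:gen}).

\begin{remark}
The A-model in this article is sheaf-theoretic. We do not compare it with a category defined by pseudoholomorphic curves, and we know of no such category in this generality. Like Woodward's quasimap theory \cite{Wo}, it is built on the linear presentation of $T(\bS)$, and no mirror map appears. Our proofs use neither convexity nor the theorem of \cite{HL}.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{t:intro}}

\subsubsection{The harmonic oscillator}
The equations \eqref{e:delzant} are built from copies of the single equation $p=\pi(x^2+\xi^2)$. We show that the sheaves which satisfy it are the modules over the endomorphism algebra of the factorization $z=z^{1/2}\cdot z^{1/2}$ (Theorem \ref{t:osc}). Here $z^c$ is the continuation map for rotation through $c$ turns. Potentials add under tensor products, so the whole category of $T(\bS)$ is governed by a factorization of $\sum u_iq^{a_i}z^{n_i}$. This step is a continuous version of the known description of a disc with marked points by factorizations of a power of $z$ \cite{DK,Na2}.

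\subsubsection{Change of generator}
Away from the toric boundary every $q^{a_i}z^{n_i}$ is divisible by $q$. There we may replace the generator above, which involves square roots, by the factorization $W=q\cdot(W/q)$. We prove that the resulting equivalence respects the skeleton (Proposition \ref{p:ms}). The coherent--constructible correspondence then reduces the theorem to commutative algebra.

The description of non-exact manifolds by sheaves originates in \cite{Ta2}; see also \cite{IK,KPS}. Sheaf quantizations of rotations are used in \cite{Ta2,Ch}. The dictionary between sheaves and rings with real exponents is due to Vaintrob and to Kuwagaki and Zhang \cite{KZ}. The idea of obtaining toric A-models by reduction appears in \cite{Te,Na1}.

\subsection{Structure of the article}
Section \ref{s:back} contains background. Section \ref{s:amodel} defines the A-model, and Section \ref{s:dual} computes it. Section \ref{s:app} gives applications. The proof of Theorem \ref{t:osc} is postponed to Section \ref{s:osc}.

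\section{Background}\label{s:back}

All categories are stable and $\C$-linear, and all functors and $\Hom$ complexes are derived. Stacky fans are finite and simplicial, and $\sigma[1]$ denotes the chosen generators of a cone $\sigma$. The toric stack of a fan is covered by charts indexed by its cones. Each chart is the quotient of a smooth affine variety by a finite abelian group.

\subsection{Microlocal sheaves}\label{s:micro}
We use the estimates for the microsupport $\ms$ and the involutivity theorem from \cite[\S5.4, \S6.5]{KS}; see \cite{RS} for unbounded complexes. Closed microsupport conditions are preserved by colimits, cones and summands. We also use Tamarkin's estimate for non-proper direct images \cite{Ta1}, \cite[\S1]{GS}.

\smallskip
\noindent{\bf (P)} \emph{Let $V$ be a vector space and $f:Y\times V\to Y$ the projection. Every point of $\ms(f_!F)$ or $\ms(f_*F)$ is a limit of points $(y_k;\eta_k)$ for which there exist $(y_k,v_k;\eta_k,\eta_k')\in\ms(F)$ with $\eta_k'\to0$.}
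\smallskip

Let $Y=S\times\R$ or $S\times\R/\Z$, with last coordinate $t$ and dual coordinate $\tau$. The \emph{Tamarkin category} $\cT(Y)\subset\Sh(Y)$ consists of the sheaves for which $F*\C_{[0,\infty)}\to F$ is an isomorphism, where $*$ is convolution in $t$ with proper supports. Such sheaves have $\ms(F)\subset\{\tau\ge0\}$. We put $\ms^+(F)=\ms(F)\cap\{\tau=1\}$. The next lemma is familiar in this subject, and we include a proof.

\begin{lemma}\label{l:closure}
Let $Z\subset T^*Y$ be closed, conic and invariant under translation in $t$, and let it contain the zero section. If $F\in\cT(Y)$ and $\ms^+(F)\subset Z$, then $\ms(F)\subset Z$.
\end{lemma}
\begin{proof}
Consider $F'=F*\C_{\{0\le t<c\}}$ on $Y\times\R_c$. By the estimate for proper direct images, the coordinate $\alpha$ dual to $c$ satisfies $|\alpha|\le\tau$ on $\ms(F')$, and $\tau=0$ on the part of $\ms(F')$ over the complement of $Z$. So $\alpha=0$ on that part, and by involutivity it is invariant under translation in $c$. It is empty because $F'=0$ for $c<0$. Non-characteristic restriction gives $\ms(F*\C_{[0,c)})\subset Z$. Finally, $F$ is the colimit of these sheaves as $c\to\infty$.
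\end{proof}

The Fourier transform $F(y,t)\mapsto\int_yF(y,t-y\eta)$, where $\int$ denotes direct image with proper supports, is an equivalence of Tamarkin categories \cite{Ta1}. Its inverse has the opposite sign and a shift $[1]$. Applying (P) to both shows that it moves $\ms^+$ by the contact transformation which turns the covector of $y$ into the coordinate $\eta$. Any other variables are parameters.

\subsection{Convolution and cones}\label{s:cones}
Let $\bH$ be a product of lines and circles, whose last factor has coordinate $t$. Let $V$ be its Lie algebra and $e=\partial_t\in V$. Convolution makes $\Sh(\bH)$ and $\cT(\bH)$ symmetric monoidal. We write $T_h$ for translation by $h$.

Let $\Gamma\subset V^*$ be a closed convex polyhedral cone. Let $\cO_\Gamma$ be the direct image in $\bH$, with proper supports, of the dualizing complex of the relative interior of $-\Gamma^\vee$. It is an idempotent algebra, and $\cO_\Gamma*\cO_{\Gamma'}=\cO_{\Gamma\cap\Gamma'}$. A sheaf on $\bH\times S$ is an $\cO_\Gamma$-module if and only if its microsupport lies over $\Gamma$. The cone of $F\to F*\cO_\Gamma$ has no microsupport over the interior of $\Gamma$. These statements are the microlocal cut-off lemma \cite[\S5.2]{KS}, \cite{KZ}. We write $\cT_\Gamma$ for the category of $\cO_\Gamma$-modules in $\cT(\bH)$.

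For $v\in\Gamma^\vee$, inclusion of cones gives a map $z^v:T_{-v}\cO_\Gamma\to\cO_\Gamma$. Let $\C[\Gamma^\vee]$ be the monoid algebra with real exponents, graded by $\bH$ so that $z^v$ has weight $-v$. The maps $z^v$ define a symmetric monoidal functor
\[
\iota:\{\text{graded $\C[\Gamma^\vee]$-modules}\}\longrightarrow\cT_\Gamma
\]
which preserves colimits and sends a free module with generator of weight $h$ to the translate of the unit by $h$ \cite{BH,KZ}. It is compatible with shrinking $\Gamma$ and with homomorphisms of groups. If $t\in\R/\Z$, then $q=z^e$ is an endomorphism of the identity functor. A sheaf $A$ with $\ms(A)\subset\{\tau\ge0\}$ then lies in $\cT(\bH)$ if and only if $A[q^{-1}]=0$.

Let $\mathcal M$ be a module category over $\mathcal A=\cT(\bH)$ or $\cT_\Gamma$. We call $E\in\mathcal M$ a \emph{generator} if the right adjoint $\iHom(E,-)$ of $A\mapsto A*E$ is conservative and preserves colimits. The map $A*\iHom(E,F)\to\iHom(E,A*F)$ is then an isomorphism. Indeed, as a function of $A\in\Sh(\bH)$ it is a map of kernels, and it is an isomorphism for the invertible objects $A=\C_{\{h\}}$. By the Barr--Beck theorem \cite[\S4.7]{Lu},
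\begin{equation}\label{e:bb}
\iHom(E,-):\mathcal M\xrightarrow{\ \sim\ }\Mod_{\iEnd(E)}(\mathcal A).
\end{equation}

\subsection{The coherent--constructible correspondence}
Put $\tilde N=N\oplus\Z e$ and $\tilde M=M\oplus\Z$, and let $\bH=\tilde N_\R/\tilde N$. For a stacky fan $\bP\subset\tilde M$, let
\[
\Lambda_\bP=\bigcup_{\sigma\in\bP}\sigma^\perp\times\sigma\subset T^*\bH,\qquad
\sigma^\perp=\{h\mid\langle\rho,h\rangle\in\Z\text{ for all }\rho\in\sigma[1]\}.
\]

\begin{theorem}[\cite{FLTZ,Ku}; see also \cite{BH,KZ}]\label{t:ccc}
If $\ms(A)$ lies over the support $|\bP|$, then $A=\lim_{\sigma\in\bP}A*\cO_\sigma$. There is a symmetric monoidal equivalence $\Sh_{\Lambda_\bP}(\bH)\simeq\QCoh(T(\bP))$ which is linear over the ring of characters $z^v$, $v\in\tilde N\cap|\bP|^\vee$.
\end{theorem}
\begin{proof}
We recall the argument, since we need the linear structure. The fibre $A'$ of $A\to\lim A*\cO_\sigma$ is killed by every $\cO_\sigma$. Suppose $A'\ne0$. Let $\sigma$ be maximal among the cones whose relative interior contains a covector $v$ of $\ms(A')$. Choose a polyhedral conic neighbourhood $\Gamma$ of $v$ in which all covectors of $\ms(A')$ belong to $\sigma$. Then $A'*\cO_\Gamma=A'*\cO_\Gamma*\cO_\sigma=0$. This contradicts $v\in\mathrm{Int}\,\Gamma$.

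Convolution with $\cO_\sigma$ preserves the condition $\Lambda_\bP$, because its fibres are subgroups. Hence $\Sh_{\Lambda_\bP}=\lim_\sigma\Sh_{\Lambda_\sigma}$. On $\tilde N_\R$, the condition $\Lambda_\sigma$ says that a sheaf is constant on the half-open boxes where all $\lfloor\langle\rho,h\rangle\rfloor$, $\rho\in\sigma[1]$, are constant. Such sheaves are presheaves on the ordered group $\Z^{\sigma[1]}$, and the translates of $\cO_\sigma$ are the representable ones. This is the category of torus-equivariant sheaves on the chart of $\sigma$. Dividing by $\tilde N$ removes the equivariance. The identifications, the restriction functors and the maps $z^v$ all come from homomorphisms of ordered groups, so they glue.
\end{proof}

\subsection{A comment on matrix factorizations}
Let $R$ be a graded commutative ring concentrated in even degrees, and let $\mathsf w\in R$ have degree $2$. A factorization of $\mathsf w$ is a finite projective graded module with an endomorphism of degree $1$ whose square is $\mathsf w$. If $R$ has a second grading by weights, then $\mathsf w$ and the endomorphism have weight $0$. For $\mathsf w=fg$ we write
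\[
\{f,g\}=(R\oplus R\psi,\ f\partial_\psi+g\psi),\qquad \psi\text{ odd},\ \psi^2=0.
\]
Thus $P\otimes\{f,0\}$ is the cone of $f$ on $P$. We use the following standard row operation.

\begin{lemma}\label{l:row}
Suppose the differential of $P$ is $fX$, where $X^2=g'\in R$. Then $P\otimes\{f,g\}\cong P^\natural\otimes\{f,g+fg'\}$, where $P^\natural$ is $P$ with zero differential.
\end{lemma}
\begin{proof}
Conjugation by $1-\psi X$ fixes $\psi$ and sends $\partial_\psi$ to $\partial_\psi+X-g'\psi$.
\end{proof}

Let $W$ be a function on a toric stack or on a formal completion of one. On each chart, take the idempotent completion of the category of equivariant factorizations of $uW$, where $u$ is an invertible variable of degree $2$. We denote by $\MF(-,W)$ the limit of these categories over the charts. In the algebraic case this is the usual idempotent complete category of matrix factorizations \cite{Pr}.

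\section{The microlocal category of a toric Landau--Ginzburg model}\label{s:amodel}

\subsection{The oscillator equation}
Let $(\theta,x)\in\R^2$ have dual coordinates $(p,\xi)$. Put $\zeta=x+{\tt i}\xi$, and $\alpha=\arg(\zeta)/2\pi\in\R/\Z$ when $\zeta\neq0$. An object of a Tamarkin category, possibly with further variables, is a \emph{solution} if
\[
p=\pi(x^2+\xi^2)\quad\text{on }\ms^+.
\]
Along the characteristics of this equation, $\zeta e^{-2\pi{\tt i}\theta}$ and $t+x\xi/2$ are constant. The next lemma is the theorem of Guillermou, Kashiwara and Schapira \cite{GKS} for this Hamiltonian, which does not have compact support.

\begin{lemma}\label{l:prop}
Restriction to any value of $\theta$ is an equivalence from solutions to the Tamarkin category in the remaining variables. The set $\ms^+$ of a solution is the union of the characteristics through $\ms^+$ of its restriction.
\end{lemma}
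\begin{proof}
On $|\theta|<1/4$ use the classical lens coordinates
\[
s=\tan2\pi\theta,\qquad y=x/\cos2\pi\theta,\qquad t'=t+sx^2/2.
\]
The equation becomes $p_s=\eta^2/2$, where $p_s$ and $\eta$ are dual to $s$ and $y$. After the Fourier transform in $y$, the variable $\eta$ is a coordinate on the base. Adding $s\eta^2/2$ to $t'$ then turns the equation into $p_s=0$. By Lemma \ref{l:closure}, the transformed solutions are exactly the sheaves
\begin{equation}\label{e:free}
F_0(\eta,t'+s\eta^2/2),
\end{equation}
and they are equivalent to the category of the sheaves $F_0$. This proves the lemma over all subintervals of $|\theta|<1/4$. The general case follows by translating and gluing.
\end{proof}

By iteration, the same holds for $r$ pairs $(\theta_i,x_i)$ and the $r$ equations $p_i=\pi|\zeta_i|^2$.

\subsection{Sheaves on a toric reduction}
Let $\bH$ be as in Section \ref{s:cones}, and let $\nu_1,\dots,\nu_r\in V$. Write points of $T^*(\bH\times\R^r)$ as $(h,x;v,\xi)$, so that $\tau=\langle v,e\rangle$.

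\begin{defn}
The category $\cD(\bH,\nu)$ consists of the $F\in\cT(\bH\times\R^r)$ such that $\pi|\zeta_i|^2=\langle v,\nu_i\rangle$ on $\ms^+(F)$ for all $i$.
\end{defn}

It is a module over $\cT(\bH)$. For $\bH=\R_\theta\times\R_t$ and $\nu_1=\partial_\theta$ we get the category of solutions in one pair of variables, which we call $\cC$.

Let $S$ be a solution on $\R^r_\theta\times\R^r_x\times\R_t$ and let $A\in\cT(\bH)$. We define $A*S$ as the direct image of $A\boxtimes S$, with proper supports, under
\[
(h,\theta,x,t)\mapsto\Big(h+\sum\theta_i\nu_i+te,\ x\Big).
\]
By (P) it lies in $\cD(\bH,\nu)$. When $A$ is the unit we denote it by $\nu_!S$.

\begin{lemma}\label{l:adj}
Let $B=S|_{\theta=0}$, and let $*_t$ denote convolution in $t$ alone. For $F\in\cD(\bH,\nu)$ there is a natural isomorphism $\Hom(A*S,F)\cong\Hom(A*_tB,F[r])$.
\end{lemma}
\begin{proof}
Let $f(h,\theta,x)=(h+\sum\theta_i\nu_i,x)$. Then $A*S=f_!(A*_tS)$, so the left side is $\Hom(A*_tS,f^*F[r])$. Both sheaves are solutions in the variables $(\theta_i,x_i)$. By Lemma \ref{l:prop} we may restrict to $\theta=0$.
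\end{proof}

Objects of $\cC$ have $p\ge0$ on their microsupport. So $\C[z^c]_{c\ge0}$ acts through $\iota$, with $z^c:T_{-c}\to\mathrm{id}$ for translation in $\theta$. Adjoin an invertible variable $u$ of weight $1$ and degree $2$, and consider the factorizations of $uz$
\[
P_c=\{z^c,uz^{1-c}\},\qquad 0<c\le1/2.
\]
By Lemma \ref{l:row}, $P_c$ is a summand of the cone of $z^c$ on $P_{1/2}$. The following theorem is proved in Section \ref{s:osc}. Exterior products are convolved in $t$.

\begin{theorem}\label{t:osc}
There is an object $E\in\cC$ with the following properties.
\begin{enumerate}
\item For every $(\bH,\nu)$, the object $\nu_!E^{\boxtimes r}$ is a generator of $\cD(\bH,\nu)$, with endomorphism algebra $\nu_!(\iEnd(E)^{\boxtimes r})$.
\item There is an isomorphism of algebras $\iEnd(E)\cong\iota\,\End(P_{1/2})$.
\item Let $E_c\in\cC$ be the object corresponding to $P_c$. For $c$ in an uncountable set $J\subset[1/3,1/2)$, every point of $\ms^+(E_c)$ satisfies $t+x\xi/2=0$, and also $\theta-\alpha\in\{0,-c\}$ modulo $\Z$ if $\zeta\ne0$.
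\item The ring $\C[u^{\pm1}]$ maps isomorphically to the graded centre $\bigoplus_{j\in\Z}\Hom(T_j,\mathrm{id})$ of the $\cT(\R^2)$-module $\cC$.
\end{enumerate}
\end{theorem}

Part (4) says that a full turn acts on $\cC$ as the shift $[2]$. It also says that the resulting action of $\C[u^{\pm1}]$ is intrinsic, up to rescaling $u$ by a constant.

From now until Section \ref{s:osc}, let $\bH=\tilde N_\R/\tilde N$ and $\nu_i=(n_i,a_i)\in\tilde N$, and write $\cD=\cD(\bH,\nu)$. Its defining condition is \eqref{e:delzant}. Let $\Gamma_0=\{\tau\ge0,\ \langle v,\nu_i\rangle\ge0\}$ be the cone over $\Delta$. Theorem \ref{t:osc} and \eqref{e:bb} describe the whole category.

\begin{corollary}\label{c:tdual}
Let $P=\bigotimes_i\{z^{\nu_i/2},u_iz^{\nu_i/2}\}$, a factorization of $\mathsf w=\sum_iu_iq^{a_i}z^{n_i}$. Then
\[
\cD\simeq\cT(\bH)\otimes_{\cT(\R^2)^{\otimes r}}\cC^{\otimes r}\simeq\Mod_{\iota\End(P)}(\cT_{\Gamma_0}).
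\]
\end{corollary}

Each $\nu_i$ is zero in $\bH$. Hence the centres of the $r$ copies of $\cC$, together with $q$, make $\cD$ linear over $\C[q][u_1^{\pm1},\dots,u_r^{\pm1}]$.

\subsection{Skeleta and bulk parameters}
On the part of \eqref{e:delzant} where all $\zeta_i\ne0$, the quotient by the characteristics is
\[
\varpi(h,x;v,\xi)=\Big(h-\sum\alpha_i\nu_i+\tfrac12(x\cdot\xi)e;\ v\Big)\in T^*\bH\cap\{\tau=1\}.
\]
Let $\Gamma=\{v\mid \tau\ge0,\ \langle v,\nu_i\rangle\ge3\tau\text{ for all }i\}\subset\Gamma_0$.

\begin{defn}
A \emph{model} of $\bSc$ is a stacky fan $\bP\subset\tilde M$ supported in $\Gamma$ whose cones in $\{\tau=0\}$ form $\bSc$. The \emph{standard model} is the product of $\bSc$ with the ray generated by $(0,1)$.
\end{defn}

The standard model is supported in $\Gamma$ by Clarke's inequality and because $a_i\ge3$. For $\Lambda=\Lambda_\bP$, let $\cD_\Lambda\subset\cD$ consist of the sheaves with $\ms^+\subset\varpi^{-1}(\Lambda)$. Put $O=\C[[q]]$.

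\begin{defn}\label{d:W}
For $b_1,\dots,b_r\in O^\times$, let
\[
\cW^\infty_\Lambda=\cD_\Lambda\otimes_{\C[q][u_1^{\pm1},\dots,u_r^{\pm1}]}O[u^{\pm1}],\qquad u_i\mapsto b_iu.
\]
Let $\cW_\bP\subset\cW_\Lambda^\infty$ consist of the objects on which the cone of $q$ is compact. For the standard model we denote this category by $\cW(T(\bS),w(\bSc))$.
\end{defn}

Compact objects among sheaves on a conic skeleton form its wrapped Fukaya category \cite{GPS}. Definition \ref{d:W} imposes the $q$-adic form of this finiteness condition.

\section{Microlocal, formal, and algebraic duality}\label{s:dual}

Fix a model $\bP$. Let $\cY=T(\bP)\times_{\mathbb A^1}\mathrm{Spec}\,O$, where the map to $\mathbb A^1$ is $q$, and let $\fY$ be its $q$-adic completion. The stack $\cY$ is regular, its generic fibre is $T(\bSc)_K$, and $W=\sum b_iq^{a_i}z^{n_i}$ is a regular function on it divisible by $q^3$.

\subsection{Change of generator}
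Let $\cD_\Gamma\subset\cD$ be the category of objects whose microsupport lies over $\Gamma$. By Lemma \ref{l:closure} it contains $\cD_\Lambda$. By Corollary \ref{c:tdual} it is $\Mod_{\iota\End(P)}(\cT_\Gamma)$, where we now regard $P$ as a factorization over $\C[\Gamma^\vee][u_i^{\pm1}]$. Any factorization $Q$ obtained from twists of $P$ by cones and summands defines an object ${\bf Q}\in\cD_\Gamma$. The functor $\iHom({\bf Q},-)$ preserves colimits, and $\iEnd({\bf Q})=\iota\,\End(Q)$. We use
\[
P_c=\bigotimes_i\{z^{c_i\nu_i},u_iz^{(1-c_i)\nu_i}\}\quad(c\in[1/3,1/2]^r),\qquad G=\{q,\mathsf w/q\}.
\]
Here ${\bf P}_c=\cO_\Gamma*\nu_!S_c$, with $S_c=E_{c_1}\boxtimes\dots\boxtimes E_{c_r}$. By the choice of $\Gamma$, the differential of $P_c$ is divisible by $q$. Lemma \ref{l:row} gives
\begin{equation}\label{e:key}
P_c\otimes\{q,0\}\cong P_c^\natural\otimes G.
\end{equation}
So ${\bf G}$ is defined, and it is a summand of the cone of $q$ on ${\bf P}_c$ for \emph{every} $c$.

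The object ${\bf G}$ is a generator of $\cD_\Gamma$. Indeed, if $\iHom({\bf G},F)=0$, then \eqref{e:key} shows that $q$ is invertible on $\iHom({\bf P},F)\in\cT(\bH)$. This forces $\iHom({\bf P},F)=0$, so $F=0$.

\subsection{Comparison of microsupports}
Besides $\Lambda_\bP$, we consider the larger closed set
\[
\Lambda'_\bP=\bigcup_{\sigma\in\bP}(\sigma\cap\{\tau=0\})^\perp\times\sigma.
\]
It contains the full torus fibres over the bounded cells of $\bP\cap\{\tau=1\}$, and it imposes conditions only along the unbounded cells. Definition \ref{d:W} also defines $\cW^\infty_{\Lambda'_\bP}$.

\begin{proposition}\label{p:ms}
Let $\Lambda$ be $\Lambda_\bP$ or $\Lambda'_\bP$. An object $F\in\cD_\Gamma$ lies in $\cD_\Lambda$ if and only if $\ms(\iHom({\bf G},F))\subset\Lambda$.
\end{proposition}
\begin{proof}
The set $\Lambda\cap\{\tau=0\}$ is invariant under translation in $t$. Apply Lemma \ref{l:closure} to the union of the $t$-translates of $\Lambda$. It shows that for $A\in\cT(\bH)$ the conditions $\ms(A)\subset\Lambda$ and $\ms^+(A)\subset\Lambda$ agree. Let $\mathcal B$ be the category of such $A$.

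For $c\in J^r$, let $\Lambda^c$ be the union of the translates of $\Lambda$ by $\pm\sum_{i\in I}c_i\nu_i$, for $I\subset\{1,\dots,r\}$. Then
\begin{equation}\label{e:generic}
\bigcap_{c\in J^r}\Lambda^c=\Lambda.
\end{equation}
To see this, take $(h;v)$ in the intersection. As $J$ is uncountable, we can choose $c_1,\dots,c_r$ linearly independent over $\mathbb Q$ modulo the rational span of $1$ and the numbers $\langle\rho,h\rangle$, $\rho\in\bP[1]$. Then $\langle\rho,h\rangle\pm\sum_Ic_i\langle\rho,\nu_i\rangle\in\Z$ forces $\langle\rho,h\rangle\in\Z$. So $(h;v)\in\Lambda$.

\emph{Step 1. If $A\in\mathcal B$, then $A*{\bf G}\in\cD_\Lambda$.}
Let $(h,x;v,\xi)\in\ms^+(A*S_c)$. By (P) there are $(h_k;v_k)\in\ms(A)$ and $(\theta_k,x_k,t_k;p_k,\xi_k,\tau_k)\in\ms(S_c)$ with
\[
h_k+\sum\theta_{k,i}\nu_i+t_ke\to h,\qquad (x_k,\xi_k,v_k,\tau_k)\to(x,\xi,v,1).
\]
As $v\in\Gamma$, all $\zeta_i$ are nonzero. By Theorem \ref{t:osc}(3), $t_k\to-x\cdot\xi/2$. Along a subsequence, each $\theta_{k,i}$ tends to $\alpha_i$ or to $\alpha_i-c_i$ modulo $\Z$. So $(h_k;v_k)$ tends to the translate of $\varpi(h,x;v,\xi)$ by some $\sum_Ic_i\nu_i$. Therefore $\varpi(\ms^+(A*{\bf P}_c))\subset\Lambda^c$. By \eqref{e:key} the same bound holds for $A*{\bf G}$, for every $c\in J^r$. Now apply \eqref{e:generic}.

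\emph{Step 2. If $F\in\cD_\Lambda$, then $\iHom({\bf G},F)\in\mathcal B$.}
Let $B_c=S_c|_{\theta=0}$. On $\bH\times\R^r_x\times\R_t$, let $g(h,x,t)=(h+te,x)$, and let $\mathrm{pr}$ be the projection to $\bH$. By Lemma \ref{l:adj}, $\iHom({\bf P}_c,F)$ is a shift of
\[
\big(\mathrm{pr}_*\,\mathcal Hom(B_c,g^*F)\big)*\C_{[0,\infty)}.
\]
The last convolution does not change $\ms^+$. By Lemma \ref{l:closure}, the homogeneous equations $\pi(x_i^2\tau^2+\xi_i^2)=\tau\langle v,\nu_i\rangle$ hold on all of $\ms(F)$. In particular,
\begin{equation}\label{e:nonchar}
v=0\ \Longrightarrow\ \xi=0\qquad\text{on }\ms(F).
\end{equation}
So the microsupports of $B_c$ and $g^*F$ meet only in the zero section, and the microsupport of $\mathcal Hom$ is contained in their difference.

Let $(h;v)\in\ms^+(\iHom({\bf P}_c,F))$. By (P) there are points
\[
(h_k+t_ke,x_k;v_k,\xi_k)\in\ms(F),\qquad(x_k,t_k;\xi'_k,\tau'_k)\in\ms(B_c)
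\]
with $(h_k;v_k)\to(h;v)$, $\xi_k-\xi_k'\to0$ and $\tau'_k\to1$. The equations defining $\cD$ bound $(x_k,\xi_k)$. Pass to a subsequence with limit $(x,\xi)$. All $\zeta_i$ are nonzero, since $v\in\Gamma$. By Theorem \ref{t:osc}(3), $t_k\to-x\cdot\xi/2$ and $\alpha_i\in\{0,c_i\}$. The image under $\varpi$ of the limit point of $\ms^+(F)$ is therefore $(h-\sum_Ic_i\nu_i;v)$ for some $I$. Hence $(h;v)\in\Lambda^c$. Again we conclude by \eqref{e:key} and \eqref{e:generic}.

Step 2 is one implication of the proposition. For the other, suppose $A=\iHom({\bf G},F)\in\mathcal B$. By \eqref{e:bb}, $F$ is a colimit of the objects $A*\iEnd({\bf G})^{*k}*{\bf G}$. The sheaves $A*\iEnd({\bf G})^{*k}$ are built from shifts of $A$ by sums and cones, since the generators of $G$ have weight $0$. So they lie in $\mathcal B$, and Step 1 applies.
\end{proof}

\subsection{Formal duality}
The factorization $G$ is defined over $\C[q,z^{\nu_i-e}][u_i^{\pm1}]$, which involves only lattice characters. Also $q$ is a boundary in $\End(G)$, so every module $A$ over it has $A[q^{-1}]=0$. Proposition \ref{p:ms} therefore gives $\cD_\Lambda\simeq\Mod_{\End(G)}(\Sh_\Lambda(\bH))$.

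Now set $u_i=b_iu$, and from here on write $G=\{q,uW/q\}$. With Theorem \ref{t:ccc} we obtain
\begin{equation}\label{e:big}
\cW_\Lambda^\infty\simeq\Mod_{\End(G)}(\Sh_\Lambda(\bH)),\qquad
\cW^\infty_{\Lambda_\bP}\simeq\Mod_{\End(G)}(\QCoh(\cY)).
\end{equation}

\begin{theorem}\label{t:main}
For every model $\bP$ there is an $O[u^{\pm1}]$-linear equivalence $\cW_\bP\simeq\MF(\fY,W)$.
\end{theorem}
\begin{proof}
The last category in \eqref{e:big} is the limit of its restrictions to the charts, and compactness may be checked on charts. So we work on one chart. Since $q$ is a boundary in $\End(G)$, we may replace its coordinate ring by the $q$-adic completion $R$. This ring is regular of finite dimension. All modules are equivariant for a finite abelian group, and we allow twists by its characters without mention. We show that $Q\mapsto\Hom(G,Q)$ is the required equivalence.

Let $Q$ be a factorization. By Lemma \ref{l:row}, $G^\vee\otimes G$ is a sum of shifts of $\{q,0\}$. Since $R$ is regular, the periodic complex $Q\otimes G^\vee$ lies in the thick subcategory generated by $R[u^{\pm1}]$. Hence $Q\otimes\{q,0\}$ lies in the thick subcategory generated by $G$. It follows that the cone of $q$ on $\Hom(G,Q)$ is compact. It also follows that
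\[
\Hom(Q,Q')\longrightarrow\Hom_{\End(G)}(\Hom(G,Q),\Hom(G,Q'))
\]
is an isomorphism modulo $q$. Both sides are derived $q$-complete, the right side because its first argument vanishes after inverting $q$. So the functor is fully faithful.

Conversely, let $F$ be a semi-free $\End(G)$-module on which the cone of $q$ is compact. Let $Q$ be the $q$-adic completion of $F\otimes_{\End(G)}G$. It is a factorization of $uW$, possibly of infinite rank. The module $\Hom(G,Q)$ is the completion of $F$. It is quasi-isomorphic to $F$, because $q$ is null-homotopic on both.

By compactness, $Q\otimes\{q,0\}$ is a homotopy retract of a factorization of finite rank. Reducing modulo $q$, the periodic complex $\bar Q=Q/qQ$ is a homotopy retract of a complex of finite rank. Let $\epsilon$ be the corresponding homotopy idempotent. The cone $\bar Q_0$ of $1-\epsilon$ has finite rank and is homotopy equivalent to $\bar Q\oplus\bar Q[1]$. So there is an isomorphism
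\[
\bar Q\oplus\bar Q[1]\oplus\bar C\cong\bar Q_0\oplus\bar C',
\]
where $\bar C$ and $\bar C'$ are contractible. These are sums of shifts of complexes $L\otimes\{1,0\}$ with $L$ projective.

Lift $\bar C$ to a contractible factorization $C$ by using $\{1,uW\}$, and lift the decomposition of the underlying module of $Q\oplus Q[1]\oplus C$. The identity block of the differential of $\bar C'$ lifts to an invertible block. Gaussian elimination splits off a contractible factorization and leaves a factorization $Q_0$ of finite rank. Thus $F$ is a summand of $\Hom(G,Q_0)$.
\end{proof}

Theorem \ref{t:intro} is the case of the standard model.

\subsection{Algebraic duality}

\begin{theorem}\label{t:alg}
Let $Z\subset\cY$ be the closure of $\{W=dW=0\}\subset T(\bSc)_K$. If $Z$ is proper over $O$, then $\cW_{\bP,K}\simeq\MF(T(\bSc)_K,W)$.
\end{theorem}
\begin{proof}
Coherent sheaves on the zero fibre of $W$ extend from the generic fibre to $\cY$. So $\MF(T(\bSc)_K,W)$ is the idempotent completion of $\MF(\cY,W)[q^{-1}]$. By Theorem \ref{t:main}, we must compare $\cY$ with $\fY$.

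Let $\mathcal J$ be the ideal generated on each chart by $W$ and its derivatives along $O$-linear derivations. It cuts out $Z$ away from $q=0$. For algebraic or formal factorizations $Q,Q'$, it annihilates the coherent cohomology sheaves of $\mathcal Hom(Q,Q')$. Modulo a subsheaf killed by a power of $q$, these sheaves therefore have proper support. Hence the cohomology groups of $\Hom(Q,Q')$ are finite extensions of finite $O$-modules and of modules killed by a power of $q$. In particular, algebraic $\Hom$ complexes are derived $q$-complete, so the completion functor is fully faithful.

Let $Q'$ be a formal factorization. The functor $\Hom(-,Q')[q^{-1}]$ on $\MF(T(\bSc)_K,W)$ takes values of finite rank over $K[u^{\pm1}]$. This category is smooth over $K[u^{\pm1}]$, as is the category of factorizations of any function on a smooth orbifold \cite{Pr}. So the functor is representable \cite{TV}, say by $Q_0$. Let $Q''$ be the cone of $Q_0\to Q'$ in $\cW_{\bP,K}$. It receives no maps from algebraic objects, and we must show that it is zero. Replacing it by $Q''\oplus Q''[1]$, we may assume that it comes from $\MF(\fY,W)$.

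By properness, each closed point $y$ of $Z_K$ is a point of the generic fibre of a chart of $\fY$. The complex of maps to $Q''$ from the factorization attached to the residue field of $y$ is, up to shift, the fibre of $Q''$ at $y$. So this fibre is acyclic, and $Q''$ is contractible near $y$. At the other closed points of the generic fibres of the charts, $\mathcal J$ is the unit ideal. Thus the cohomology sheaves of $\mathcal End(Q'')$ are killed by a power of $q$, and $Q''=0$ in $\cW_{\bP,K}$.
\end{proof}

\subsection{Generation by the skeleton}
Restricting to a Lagrangian skeleton loses nothing over $K$.

\begin{proposition}\label{p:gen}
The inclusion $\cW^\infty_{\Lambda_\bP}\subset\cW^\infty_{\Lambda'_\bP}$ becomes an equivalence when $q$ is inverted on morphisms.
\end{proposition}
\begin{proof}
We use \eqref{e:big}. By Theorem \ref{t:ccc}, an object $A$ of the larger category is a finite limit of the objects $A*\cO_\sigma$. So we may assume that $\ms(A)$ lies over one cone $\sigma$.

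Use the coordinates $y_\rho=\langle\rho,h\rangle$, $\rho\in\sigma[1]$. Sheaves over $\sigma$ are $\tilde N$-equivariant sheaves on $\R^{\sigma[1]}$ for the topology of open downward closed sets \cite[\S5.2]{KS}. Let $f$ round down the coordinates with $\langle\rho,e\rangle>0$ and fix the others. It is continuous for this topology and commutes with $\tilde N$. It satisfies $y-e\le f(y)\le y$.

These inequalities give natural maps $A\to f^*A\to T_eA=A$ whose composites in both orders are $q$. The functor and the maps are linear over $\C[\sigma^\vee\cap\tilde N]$, since that action is also defined by the order. So they pass to $\End(G)$-modules. The condition $\Lambda'_\bP$ says that $A$ is already constant on half-open unit intervals in the remaining coordinates. Hence $\ms(f^*A)\subset\Lambda_\bP$.
\end{proof}

\section{Complete intersections and Berglund--H\"ubsch--Krawitz duality}\label{s:app}

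In this section we use the standard model.

\subsection{Complex coefficients}
Take $a_i=3$ for all $i$. This is a multiple of the anticanonical class, which lies in the closure of the K\"ahler cone when $\bS$ is convex. For $b_i\in\C^*$ we get $W=q^3w(\bS)$, where $w(\bS)$ has coefficients $b_i$ and may have a constant term. Theorem \ref{t:alg} gives the following, after rescaling $u$.

\begin{corollary}\label{c:const}
Let $(\bS,\bSc)$ be a Clarke dual pair. If the singular locus of $\{w(\bS)=0\}$ is proper, then $\cW_K(T(\bS),w(\bSc))\simeq\MF(T(\bSc)_K,w(\bS))$.
\end{corollary}

\begin{example}
Let $T(\bS)=\mathbb P^1$ and $\bSc=0$, so that the skeleton is the equator. Take the vectors $1,-1,0$ with bulk parameters $1,1,-\lambda$. The mirror potential is $z+z^{-1}-\lambda$, and $\cW_K\ne0$ exactly when $\lambda=\pm2$. These are the values predicted by the two holomorphic discs bounded by the equator.
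\end{example}

\subsection{Mirrors for nef anticanonical complete intersections}
Let $A_1,\dots,A_{k+1}$ be a nef partition of a reflexive polytope. It defines complete intersections $X_A=V(s_1,\dots,s_k)$ with nef anticanonical divisor in a projective toric orbifold $T$. By the Cayley trick, $X_A$ and its mirror are represented by the Clarke mirror pair
\[
(V_A,\ g_1+\dots+g_k),\qquad(V^\circ_{\check A},\ \check g_1+\dots+\check g_k+w_{\check A})
\]
of \cite[\S6]{HL}. Here $V_A$ is the total space of a sum of line bundles on $T$, and $g_j$ is the fibrewise linear function given by $s_j$.

\begin{corollary}\label{c:ci}
Fix a rational K\"ahler class and bulk parameters on $V^\circ_{\check A}$. Let $X_A$ be the complete intersection over $K$ with coefficients $b_iq^{a_i}$, and suppose that its equations are transverse. Then
\[
\cW_K(V^\circ_{\check A},\check g_1+\dots+\check g_k+w_{\check A})\simeq\MF(V_{A,K},g_1+\dots+g_k).
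\]
\end{corollary}
\begin{proof}
By transversality, the critical locus of $g_1+\dots+g_k$ is $X_A$, inside the zero section. Its closure lies in $T_O$, which is proper. Apply Theorem \ref{t:alg}.
\end{proof}

The right side is the $2$-periodic form of $D^b\mathrm{Coh}(X_A)$, by Kn\"orrer periodicity \cite{Is,Hi}. When $A_{k+1}$ is trivial, the corollary applies in both directions to every Batyrev--Borisov pair, in any codimension and with orbifold singularities allowed.

\subsection{Berglund--H\"ubsch--Krawitz duality}
Let $B$ be an invertible $d\times d$ matrix of nonnegative integers, with polynomial $w_B$. Let $Q$ be a group of diagonal symmetries of $w_B$, and let $Q^t$ be the dual group. The models $([\mathbb A^d/Q],w_B)$ and $([\mathbb A^d/Q^t],w_{B^t})$ form a Clarke mirror pair in which each fan is a simplicial cone \cite{Cl}, \cite[\S5]{HL}. Corollary \ref{c:const} gives the following.

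\begin{corollary}
If $w_{B^t}$ has an isolated singularity, then for every $Q$,
\[
\cW_K([\mathbb A^d/Q],w_B)\simeq\MF([\mathbb A^d_K/Q^t],w_{B^t}).
\]
\end{corollary}

For non-isolated singularities, Theorem \ref{t:intro} gives the formal version of this statement.

\section{The harmonic oscillator and its Clifford algebra}\label{s:osc}

We now prove Theorem \ref{t:osc}. Let $E\in\cC$ be the solution with $E|_{\theta=0}=\C_{\{x=0,\,t\ge0\}}$. At the end we replace $E$ by a translate in $\theta$, which does not affect parts (1), (2) and (4).

\subsection{Generation}
Let $i$ be the inclusion of $\{x=0\}$. By Lemma \ref{l:adj}, $\iHom(\nu_!E^{\boxtimes r},F)=i^!F[r]$. The implication \eqref{e:nonchar} holds for every $F\in\cD(\bH,\nu)$, so $i$ is non-characteristic. Hence
\[
\iHom(\nu_!E^{\boxtimes r},F)=i^*F.
\]
This functor preserves colimits. It commutes with $\nu_!$ and with exterior products, which gives the formula for the endomorphism algebra.

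It remains to show that $i^*$ is conservative. First take a solution in one pair of variables, with parameters. In the notation of \eqref{e:free}, its restriction to $x=0$, $|\theta|<1/4$ is
\begin{equation}\label{e:radon}
\int_\eta F_0(\eta,t+s\eta^2/2)[1],\qquad s\in\R.
\end{equation}
This is the Fourier transform of the direct image of $F_0$ under $\eta\mapsto\eta^2/2$. That map is proper with finite fibres. So if \eqref{e:radon} vanishes, then $F_0=0$ and the solution vanishes.

In general, pull $F$ back along $(h,\theta,x)\mapsto(h+\sum\theta_i\nu_i,x)$ and apply this to one variable at a time. Restriction to $x_j=0$ is non-characteristic, so it preserves the other equations. This proves (1).

\subsection{The endomorphism sheaf}
For $E$ we have $F_0=\C_{\{t\ge0\}}$. The stalks of \eqref{e:radon} are then $R\Gamma_c(\{\eta\mid t+s\eta^2/2\ge0\},\C)[1]$. So over $|\theta|<1/4$ the sheaf $\iEnd(E)=i^*E$ is constant with stalk $\C$ on $\{\theta\ge0,\,t\ge0\}$, is constant with stalk $\C[1]$ on $\{\theta<0,\,t\ge0\}$, and vanishes for $t<0$.

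For $0<|\theta|<1/2$, Lemma \ref{l:prop} shows that $\ms^+(E)$ is conormal to $t=x^2\cot(2\pi\theta)/2$. With Lemma \ref{l:closure} and the stalks just found, this gives
\begin{equation}\label{e:parabola}
E=\C_{\{t\ge x^2\cot(2\pi\theta)/2\}}\qquad(0<\theta<1/2),
\end{equation}
and the same formula shifted by $[1]$ for $-1/2<\theta<0$. By Lemma \ref{l:prop} there is an isomorphism
\[
\varepsilon:T_{1/2}E\xrightarrow{\ \sim\ }E[1].
\]
Consequently $\mathcal H^{j}(\iEnd(E))$ is the constant sheaf on $[j/2,(j+1)/2)\times[0,\infty)$.

Let $A=\bigoplus_{w\in\frac12\Z}\Hom(T_wE,E)$, a graded dg algebra over $\C[z^{1/2}]$. Since $\End(E)=\End(E|_{\theta=0})=\C$, its cohomology is $\C[\varepsilon^{\pm1}]$.

\begin{lemma}\label{l:end}
The natural map of algebras $\iota(A)\to\iEnd(E)$ is an isomorphism. Perfect graded modules over $A_\R=A\otimes_{\C[z^{1/2}]}\C[z^c]_{c\ge0}$ embed fully faithfully in $\cC$.
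\end{lemma}
\begin{proof}
As a module, $A$ is the sum of the $\varepsilon^j\,\C[z^{1/2}]/(z^{1/2})$. The functor $\iota$ sends the summand $j=0$ to $\C_{[-1/2,0)\times[0,\infty)}[1]$. Its map to $\iEnd(E)$ is nonzero on $\mathcal H^{-1}$. Otherwise the unit would factor through $\tau_{\le-2}\iEnd(E)$, which vanishes near $\theta=0$, and the identity of $E$ would be zero. So the map is an isomorphism on $\mathcal H^{-1}$. Multiplication by $\varepsilon$ gives the other degrees.

The unit of the category of sheaves with $p\ge0$ is $\C_{\{\theta<0,\,t\ge0\}}[1]$. The complex of maps to it from its translate by $w$ is $\C$ for $w\le0$ and zero for $w>0$. So $\iota$ is fully faithful on perfect $\C[z^c]_{c\ge0}$-modules. The sum above is locally finite in $\theta$, so $\Hom(T_wE,E)$ is the weight $w$ part of $A_\R$ for every real $w$. This proves the second claim.
\end{proof}

For $0<c<1/2$, let $N_c$ be the cone of $z^c:T_{-c}E\to E$. This map is nonzero by Lemma \ref{l:end}. Fix $\theta\in(0,1/2-c)$. By \eqref{e:parabola}, the map is there a nonzero multiple of the restriction map between constant sheaves on two nested closed sets. So $N_c[-1]$ restricts to the constant sheaf on
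\begin{equation}\label{e:wedge}
\big\{\,x^2\cot(2\pi(\theta+c))/2\le t<x^2\cot(2\pi\theta)/2\,\big\}.
\end{equation}
This set has two components, $x>0$ and $x<0$. Therefore
\begin{equation}\label{e:split}
N_c=N_c^+\oplus N_c^-,\qquad H^0\End(N_c)=\C\times\C.
\end{equation}

\subsection{The algebra structure}
Regard graded $\C[z^{1/2}]$-modules as filtered complexes, with $j$th step the part of weight $j/2$. The filtration on $A$ is complete. Its $j$th graded piece has cohomology only in degree $j$, of dimension $2$.

Complete filtered complexes whose $j$th graded piece lies in degree $j$ for all $j$ form the heart of the Beilinson $t$-structure. This heart is monoidally equivalent to the ordinary category of cochain complexes \cite[Theorem 5.4]{BMS}, \cite[\S3]{Ra}. Hence
\[
A\simeq\big(D\otimes\C[z^{1/2}],\ z^{1/2}\partial\big)
\]
as an algebra, for an ordinary dg algebra $(D,\partial)$ with $D^j$ of weight $j/2$ and dimension $2$. As $z^{1/2}$ acts by zero on $H^*(A)$, the complex $D$ is acyclic and $\ker\partial=\C[\varepsilon^{\pm1}]$.

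Choose $\kappa\in D^{-1}$ with $\partial\kappa=1$. The element $\kappa\varepsilon+\varepsilon\kappa$ is closed, so it is a scalar. After adding a multiple of $\varepsilon^{-1}$ to $\kappa$, it is zero. The element $\kappa^2$ is also closed. So
\[
D=\C[\varepsilon^{\pm1}]\oplus\kappa\,\C[\varepsilon^{\pm1}],\qquad\kappa\varepsilon=-\varepsilon\kappa,\qquad\kappa^2=\beta\varepsilon^{-2}
\]
for some $\beta\in\C$. The next lemma is the reason that the mirror potential is nonzero.

\begin{lemma}
We have $\beta\ne0$.
\end{lemma}
\begin{proof}
Suppose $\beta=0$. Sending $\kappa$ and $z^{1/2}$ to zero is then a quasi-isomorphism from $A_\R$ to $(\C[z^c]_{c\ge0}/(z^{1/2}))[\varepsilon^{\pm1}]$ with zero differential. Write the endomorphisms of the cone of $z^c$ of degree $0$ and weight $0$ as $2\times2$ matrices over this ring. The diagonal entries are scalars, and they are equal for a closed endomorphism. One off-diagonal entry has degree $-1$ and weight $-c$. It vanishes, because elements of degree $-1$ have weight at most $-1/2$. So $H^0\End(N_c)$ is a local ring, by Lemma \ref{l:end}. This contradicts \eqref{e:split}.
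\end{proof}

Rescale $\varepsilon$ so that $\beta=-1/4$. In $\End(P_{1/2})$ the differential satisfies $d\psi=z^{1/2}$ and $d\partial_\psi=uz^{1/2}$. The elements
\[
\varepsilon=\partial_\psi-u\psi,\qquad\kappa=\tfrac12(\psi+u^{-1}\partial_\psi)
\]
anticommute and satisfy
\[
d\varepsilon=0,\qquad d\kappa=z^{1/2},\qquad\varepsilon^2=-u,\qquad\kappa^2=u^{-1}/4.
\]
They identify $A_\R$ with $\End(P_{1/2})$. With Lemma \ref{l:end}, this proves (2).

\subsection{Microsupports and the centre}
By Lemma \ref{l:row}, $N_c$ is the sum of $E_c$ and a shifted translate of $E_c$. So $E_c\ne0$, and by \eqref{e:split} it is $N_c^+$ or $N_c^-$. One of the two signs occurs for all $c$ in an uncountable set $J\subset[1/3,1/2)$.

The set $\ms^+(N_c^\pm)$ lies in $\ms^+(E)\cup\ms^+(T_{-c}E)$. On this union $t+x\xi/2=0$, and $\theta-\alpha\in\{\pm\frac14,\pm\frac14-c\}$ when $\zeta\ne0$. At the value of $\theta$ used in \eqref{e:wedge}, the rays with $x>0$ have $\theta-\alpha\in\{\frac14,\frac14-c\}$, and those with $x<0$ have $\theta-\alpha\in\{-\frac14,-\frac14-c\}$. These quantities are constant along characteristics. So (3) holds after translating $E$ by $-\frac14$ or $\frac14$, according to the sign.

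Finally, $\cC\simeq\cT(\R_x\times\R_t)$. As a $\cT(\R_t)$-linear functor, its identity has kernel $\C_{\{x=x',\,t\ge0\}}$, whose endomorphism complex is $\C$. The group $\R_\theta$ is contractible, so forgetting equivariance for it is fully faithful on functors. Thus the identity also has endomorphism complex $\C$ as a $\cT(\R^2)$-linear functor. Since $u$ is an isomorphism $T_1\cong[2]$, this proves (4), and completes the proof of Theorem \ref{t:osc}.\qed

\end{document}
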